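\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\w}{\mathbf{w}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\GL}{GL}

\title{The singular series of a cubic form in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

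\begin{document}

\begin{abstract}
We determine all cubic forms with integer coefficients whose singular series converges absolutely. There are three explicit families of exceptions. For every other form the tail beyond $R$ is $\mathcal{O}(R^{-1/3+\varepsilon})$, and this exponent is best possible. This removes both Davenport's Geometric Condition and the restriction to at least $10$ variables from a theorem of Bernert. It also settles the case of $9$ variables and disproves a conjecture which was proposed in order to treat that case.
\end{abstract}

\maketitle

\section{Introduction}

Let $C \in \Z[x_1,\dots,x_n]$ be a non-zero cubic form. When the Circle Method applies to the equation $C(\x)=0$, it shows that for a suitable box $\mathcal{B}$ one has
\begin{equation}\label{asymp}
\#\{\x \in \Z^n \cap P\mathcal{B}: C(\x)=0\} \sim \mathfrak{I}\,\mathfrak{S}\, P^{n-3},
\end{equation}
where $\mathfrak{I}$ is the singular integral and $\mathfrak{S}$ is the singular series. This paper is about the question for which $C$ the series $\mathfrak{S}$ converges absolutely.

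A non-trivial integer zero is known to exist for $n \ge 16$ by work of Davenport \cite{Dav}, for $n \ge 14$ by work of Heath-Brown \cite{HB}, and for $n \ge 10$ by the recent work of Bonolis, Browning, Glas and Wang \cite{BBGW}. The three proofs have a common starting point. Let $M(\x)$ be the Hessian matrix of $C$, and let $r(\x)$ and $r_p(\x)$ be its ranks over $\Q$ and over $\F_p$. One says that $C$ satisfies \textit{Davenport's Geometric Condition} if
\begin{equation}\label{gc}
\#\{\x \in \Z^n: \|\x\|_\infty \le P,\ r(\x)=r\} \ll P^{r+\varepsilon} \qquad (0 \le r \le n).
\end{equation}

\begin{oldthm}[Davenport \cite{Dav}]\label{A}
A cubic form without non-trivial integer zeros satisfies \eqref{gc}.
\end{oldthm}

Assuming \eqref{gc}, Heath-Brown \cite{HB} obtained the absolute convergence of $\mathfrak{S}$ for $n \ge 11$. Bernert saved one more variable, and the treatment of the main term in \cite{BBGW} is based on his work.

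\begin{oldthm}[Bernert \cite{Ber}]\label{B}
If $n \ge 10$ and \eqref{gc} holds, then $\mathfrak{S}$ is absolutely convergent and positive.
\end{oldthm}

He also showed that absolute convergence for $n=9$ would follow from the next statement, which is \cite[Conjecture 2]{Ber}.

\begin{conjecture}[Bernert]\label{conj}
If \eqref{gc} holds, then for $0 \le r \le n$ and $1 \le H \le R$ the number of pairs $(\h,p)$ with $\|\h\|_\infty \le H$, $R<p \le 2R$ and $r_p(\h) \le r$ is $\mathcal{O}(H^rR^{1+\varepsilon})$.
\end{conjecture}

\section{Main results}

Recall that
\[
\mathfrak{S}=\sum_{q=1}^\infty A(q), \qquad A(q)=\sum_{\substack{a \bmod q\\ (a;q)=1}} \frac{S(q,a)}{q^n}, \qquad S(q,a)=\sum_{\x \bmod q} e\left(\frac{aC(\x)}{q}\right).
\]
We call a cubic form over a field \textit{exceptional} if over the algebraic closure it can be written in one of the shapes
\[
\text{(I)}\ \ L_1Q_1+L_2Q_2, \qquad \text{(II)}\ \ \det (L_{ij})_{1 \le i,j \le 3}, \qquad \text{(III)}\ \sum_{1 \le i \le j \le 3} L_iL_jL_{ij}.
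\]
Here the $L_i$ and $L_{ij}$ are linear forms and the $Q_i$ are quadratic forms. They may be dependent or zero.

\begin{theorem}\label{thm1}
Let $C$ be a non-zero integral cubic form in any number $n$ of variables.
\begin{enumerate}
\item[(a)] If $C$ is not exceptional, then $S(q,a) \ll q^{n-4/3+\varepsilon}/\rad(q)$ for $(a;q)=1$, and
\begin{equation}\label{tail}
\sum_{q>R}\ \sum_{(a;q)=1} \frac{|S(q,a)|}{q^n} \ll R^{-1/3+\varepsilon}.
\end{equation}
\item[(b)] If $C$ is exceptional, then $\sum_q |A(q)|=\infty$.
\end{enumerate}
Thus $\mathfrak{S}$ is absolutely convergent if and only if $C$ is not exceptional.
\end{theorem}

In particular, it does not matter whether absolute values are taken inside or outside the sum over $a$.

The singular locus of an exceptional form has codimension at most $4$ in $\mathbb{A}^n$, so part (a) applies whenever this codimension is at least $5$. An example is $x_1^3+\dots+x_5^3$, which also satisfies \eqref{gc}. Here $S(p^3,a)=p^{10}$ for $p \nmid 3a$, and the left side of \eqref{tail} is $\gg R^{-1/3}/\log R$. Hence neither exponent in (a) can be improved in general. For $n \ge 15$ and under \eqref{gc}, the bound $S(q,a) \ll q^{5n/6+\varepsilon}$ of \cite{HB} does give a smaller tail.

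In the range of Theorem \ref{B}, the criterion can be stated over $\Q$. A form is \textit{non-degenerate} if no linear change of variables turns it into a form in fewer variables. We write $h(C)$ for the least $h$ such that $C=\sum_{i=1}^h L_iQ_i$ over $\Q$.

\begin{theorem}\label{thm2}
Let $C$ be non-degenerate and $n \ge 10$. Then $\mathfrak{S}$ fails to converge absolutely if and only if
\[
C=L_1Q_1+L_2Q_2 \qquad \text{or} \qquad C=L_1Q_1+b\,N_{K/\Q}(\ell),
\]
where $b$ and the forms $L_i,Q_i$ are rational and $\ell$ is a linear form over a cubic field $K$. In all other cases, and in particular if $h(C) \ge 5$, it is absolutely convergent and positive.
\end{theorem}

Under the Geometric Condition, only determinants remain once $n \ge 7$.

\begin{theorem}\label{thm3}
Suppose that $n \ge 7$ and that \eqref{gc} holds. Then $\mathfrak{S}$ is absolutely convergent if and only if $C$ is not of type \textup{(II)}. For $n \ge 10$ this is automatic, and for $n=9$ it means that $C$ is not equivalent over $\Qbar$ to the generic $3 \times 3$ determinant.

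For every $n \le 9$ there is a form satisfying \eqref{gc} whose singular series is not absolutely convergent. Conjecture \ref{conj} is false for $n=9$ and $r=4$.
\end{theorem}

We make no claim about \eqref{asymp} itself. Whether it follows from \eqref{gc} for all $n \ge 10$ is asked in \cite{Ber} and again in \cite{BBGW}.

Where \cite{HB} and \cite{Ber} use van der Corput differencing, we use the classical projection from a singular point. The closest earlier work of this kind concerns cubic threefolds, that is, $n=5$. Marquand and Viktorova \cite{MV} characterise those of positive defect by the presence of a plane or a cubic scroll, and Wang \cite{Wang} relates such subvarieties to the failure of square-root cancellation in point counts over finite fields, which is a statement about $A(p)$. Types (I) and (II) correspond to these planes and scrolls. We also borrow from \cite{Wang} the device of passing to extensions of $\F_p$. To bound the individual sums $S(p,a)$ we use a version of Zariski's theorem \cite{Zar} that a cyclic cover of the plane of prime power degree with irreducible branch curve is regular. For higher prime powers we use $p$-adic stationary phase. The divergence for type (III) comes from the moduli $p^2$.

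\subsection{Notation}

Implicit constants may depend on $C$ and on $\varepsilon>0$. A prime is \textit{large} if it exceeds a bound depending only on $C$; in particular it is then at least $5$. We write $e(x)=e^{2\pi ix}$ and $\rad(q)=\prod_{p \mid q}p$.

For a $p$-adic number or vector, $|\cdot|$ is the $p$-adic (maximum) norm, and $\x$ is \textit{primitive} if $|\x|=1$. A power series is \textit{restricted} if its coefficients tend to zero, and $\|f\|$ is then the largest of their norms. The Haar measure gives $\Z_p$ measure $1$, and $\psi$ is the character of $\Q_p/\Z_p$ with $\psi(a/p^k)=e(a/p^k)$. Thus
\[
\frac{S(p^k,a)}{p^{kn}}=I(a/p^k), \qquad \text{where} \quad I(\lambda)=\int_{\Z_p^n}\psi(\lambda C(\x))\,d\x.
\]
Finally, $\Sing C \subset \mathbb{A}^n$ is the cone $\nabla C=0$, and $c$ is its codimension.

\section{Review of $p$-adic stationary phase}

We use Hua's estimate \cite{Hua} in the following form. If $f \in \Q_p[t]$ is a cubic polynomial with leading coefficient $\beta$, then, with an absolute implicit constant,
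\begin{equation}\label{hua}
\int_{\Z_p}\psi(f(t))\,dt \ll |\beta|^{-1/3}.
\end{equation}
The next lemma is standard.

\begin{lemma}\label{basic}
Let $f$ be a restricted power series in $r$ variables over $\Q_p$.
\begin{enumerate}
\item[(a)] If some linear coefficient of $f$ has norm larger than $1$ and larger than the norms of all coefficients of higher degree, then $\int_{\Z_p^r}\psi(f)=0$.
\item[(b)] Let $f$ be a polynomial of degree at most $3$ and let $Y>0$. Suppose that the Hessian $H$ of $f$ at the origin satisfies $|H\h| \ge Y|\h|$ for all $\h$, and that the cubic coefficients have norm less than $Y$. Then $|\int_{\Z_p^r}\psi(f)| \le Y^{-r/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $b$ be the coefficient in question and fix all variables except the corresponding one. Up to a constant, $f=b(t+pg(t))$ with $\|g\| \le 1$. The map $t \mapsto t+pg(t)$ is an isometry of $\Z_p$, so the integral vanishes.

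In (b), part (a) applies to $f(\x+\h)-f(\x)$ as soon as $Y|\h|>1$. The squared modulus of the integral is therefore at most the measure of the set $|\h| \le Y^{-1}$.
\end{proof}

We also need to combine a quadratic and a cubic saving.

\begin{lemma}\label{two}
Let $p$ be any prime and $\eta=|6|^3/p$. Let
\[
f(s,t)=\ell(s,t)+\alpha s^2+\gamma st+\delta t^2+T(s,t) \in \Q_p[s,t],
\]
where $\deg \ell \le 1$ and $T$ is a cubic form. Suppose that the coefficient $\beta$ of $t^3$ satisfies $|\beta|=\|T\|>0$, and that $|\beta|,|\gamma| \le \eta|\alpha|$. Then, with an absolute implicit constant,
\[
\int_{\Z_p^2}\psi(f) \ll |\alpha|^{-1/2}|\beta|^{-1/3}.
\]
\end{lemma}

\begin{proof}
The claim is trivial unless $|4\alpha| \ge 1$. Write $\partial_sf=2\alpha(s+b+E(s,t))$, where $E(0,0)=0$ and $\|E\| \le \eta/|2|$. If $|b|>1$, then for fixed $t$ the integral over each coset of $2\Z_p$ vanishes by Lemma \ref{basic}(a).

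If $|b| \le 1$, Hensel's lemma gives a restricted power series $\sigma(t)$ over $\Z_p$ with $\partial_sf(\sigma(t),t)=0$. Translating $s$ by $\sigma(0)$ preserves $|\alpha|$ and the hypotheses, so we may assume that $\sigma(0)=b=0$. Then $\|\sigma\| \le \eta/|2|$ and $\|\sigma+\gamma t/(2\alpha)\| \le |\beta/(2\alpha)|$. Up to terms of degree at most $2$, the series $\phi(t)=f(\sigma(t),t)=\sum a_it^i$ equals
\[
\alpha\left(\sigma+\frac{\gamma t}{2\alpha}\right)^2+T(\sigma,t).
\]
This differs from $\beta t^3$ by a series of norm at most $\eta|\beta|/|4|<|3\beta|$. Hence
\begin{equation}\label{ai}
|a_3|=|\beta|, \qquad |a_i|<|3\beta| \quad (i>3).
\end{equation}
For fixed $t$ we have $f(\sigma(t)+h,t)=\phi(t)+\alpha h^2U(h)$ with $\|U-1\| \le \eta$, and $h \mapsto h\sqrt{U(h)}$ is an isometry of $\Z_p$. Our integral is thus $\int\psi(\alpha h^2)\,dh \cdot \int\psi(\phi(t))\,dt$. The first factor is $\ll |\alpha|^{-1/2}$ by Lemma \ref{basic}(b).

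For the second factor we may assume $|\beta|>1$. Cut $\Z_p$ into balls of radius $\rho$, the power of $p$ with $p^{-1} \le |\beta|\rho^3 \le p$. On each ball the Taylor terms of $\phi$ of degree at least $4$ are integral, so by \eqref{hua} the ball contributes $\mathcal{O}(|\beta|^{-1/3})$. It remains to show that only $\mathcal{O}(1)$ balls contribute.

By \eqref{ai} and Weierstrass preparation, $\phi'(t)=b'U_1(t)\prod_j(t-\theta_j)$, where $|b'| \ge |3\beta|$ and $\|U_1-1\|<1$, and there are at most two roots $\theta_j$, which are integral over $\Z_p$. For $t_0 \in \Z_p$ let $\Delta$ be the minimum of $1$ and the numbers $|t_0-\theta_j|$. Then $|\phi'(t_0)| \ge |3\beta|\Delta^2$, and the coefficient of $h^i$ in $\phi'(t_0+h)$ has norm at most $|\phi'(t_0)|\Delta^{-i}$. If $\Delta \ge p\rho/|6|$, it follows that Lemma \ref{basic}(a) applies on the ball around $t_0$. The remaining $t_0$ lie in $\mathcal{O}(1)$ balls.
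\end{proof}

For large primes, normal forms can be lifted from $\F_p$ to $\Z_p$.

\begin{lemma}\label{lift}
Let $p$ be large. Every element of $\GL_n(\F_p)$ has a lift $g \in \GL_n(\Z_p)$ such that each coefficient of $C(g\x)$ is zero or a unit. Moreover, for $p \nmid a$,
\begin{equation}\label{square}
I(a/p^2)=p^{-n}\,\#\Sing C(\F_p).
\end{equation}
\end{lemma}

\begin{proof}
Let $W$ be a scheme of finite type over $\Z$. After inverting an integer, $W$ is covered as a set by finitely many smooth subschemes, so $W(\Z_p) \to W(\F_p)$ is onto for all but finitely many $p$, by Hensel's lemma. Apply this to the finitely many subschemes of $\GL_n$ defined by the vanishing of a set of coefficients of $C(g\x)$. This gives the first claim.

A class modulo $p$ contributes to $I(a/p^2)$ only if it is singular, and then $C$ is constant modulo $p^2$ on it. The class contains a zero of $C$: this is clear for the zero class, and otherwise we apply the first claim to a matrix having the class as a column. This gives \eqref{square}.
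\end{proof}

\section{Projection from a singular point}

Neither $S(q,a)/q^n$ nor the property of being exceptional is affected by a substitution in $\GL_n(\Z)$ or by deleting variables that do not occur. In proving Theorem \ref{thm1} we therefore assume that $C$ is non-degenerate. Equivalently, $M(\x) \ne 0$ for $\x \ne 0$. For large $p$, reduction modulo $p$ preserves non-degeneracy and the value of $c$, and $\#\Sing C(\F_p) \ll p^{n-c}$. By the Nullstellensatz, a non-exceptional form stays non-exceptional over every $\Q_p$, and over $\F_p$ for large $p$.

If we take a non-zero singular point as the first basis vector, then
\begin{equation}\label{proj}
C=x_0Q(\y)+G(\y), \qquad \y=(y_1,\dots,y_{n-1}),
\end{equation}
with $Q \ne 0$. The rank of $Q$ is the rank of the Hessian at this point, and we call it the \textit{rank} of the point. We also note that for a $2 \times 2$ matrix $Y$ and column vectors $\mathbf{l},\mathbf{m}$,
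\begin{equation}\label{border}
x\det Y+\mathbf{l}^TY\mathbf{m}=\det\begin{pmatrix}\operatorname{adj}Y&\mathbf{m}\\-\mathbf{l}^T&x\end{pmatrix}.
\end{equation}

\begin{lemma}\label{geom}
Let $C$ be a non-degenerate, non-exceptional cubic form over an algebraically closed field $\Omega$ of characteristic different from $2$ and $3$.
\begin{enumerate}
\item[(a)] In any representation \eqref{proj}, and for any irreducible component $V$ of the set $Q=0$, the form $G$ generates a non-zero prime ideal of $\Omega[V]$.
\item[(b)] We have $n \ge 5$ and $c \ge 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that the claim fails. If $Q$ has rank at most $2$, then $V$ is a hyperplane, say $y_1=0$. Modulo $y_1$ the form $G$ has a linear factor $L$, so $C \in (y_1,L)$ is of type (I).

If $Q$ has rank at least $5$, then $\Omega[V]$ is factorial \cite[Exercise II.6.5]{Har}. Hence $G=LQ'+L'Q$ with linear $L,L'$, and $C=(x_0+L')Q+LQ'$ is of type (I).

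If $Q$ has rank $4$, write $Q=\det Y$ with $Y=(y_{ij})_{1 \le i,j \le 2}$, and let $\z$ denote the other variables. Give $s_i$, $t_j$ and $z_l$ the bidegrees $(1,0)$, $(0,1)$ and $(1,1)$. The substitution $y_{ij}=s_it_j$ identifies $\Omega[V]$ with the part of $\mathcal{R}=\Omega[s_1,s_2,t_1,t_2,\z]$ spanned by the bidegrees $(i,i)$. We have $G\mathcal{R} \cap \Omega[V]=G\,\Omega[V]$, so $G$ is not irreducible in $\mathcal{R}$. Hence $G=F_1F_2$ with $F_1$ irreducible of total degree at most $3$. Up to symmetry there are three cases.
\begin{itemize}
\item $F_1$ involves only $s_1,s_2$. It is then linear, say $F_1=s_1$. Thus $C \in (y_{11},y_{12})$ is of type (I).
\item $F_1$ has bidegree $(1,1)$. Then $G=LQ'+L'Q$, and $C$ is of type (I) as before.
\item $F_1$ has bidegree $(2,1)$. Then $F_1=s_1l_1+s_2l_2$ and $F_2=t_1m_1+t_2m_2$ with linear forms $l_i,m_j$ in $\y$. Thus $C=(x_0+L')\det Y+\mathbf{l}^TY\mathbf{m}$ is of type (II) by \eqref{border}.
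\end{itemize}
If $Q$ has rank $3$, the same argument works with $y_{12}=y_{21}$ and $t_i=s_i$. Now $\Omega[V]$ is the part of even degree in $\Omega[s_1,s_2,\z]$, where $\deg s_i=1$ and $\deg z_l=2$, and the three cases are $\deg F_1=1,2,3$.

(b) Every cubic surface contains a line, so all forms in at most $4$ variables are of type (I). Hence $n \ge 5$.

Suppose that $\Sing C$ has an irreducible component $\Sigma$ of dimension at least $n-3$. Take any non-zero $\x \in \Sigma$ and use it to write $C$ as in \eqref{proj}. At a singular point $(x_0,\y)$ we have $Q=G=0$ and $x_0\nabla Q+\nabla G=0$. So $\y$ is a singular point of one of the schemes $V \cap \{G=0\}$; when $V$ is a hyperplane, we use here that $\nabla Q(\y)$ is a multiple of its normal vector. By (a) these schemes are integral of dimension $n-3$, so the projection of $\Sigma$ along $\x$ has dimension at most $n-4$. All its fibres are therefore full lines, that is, $\Sigma+\Omega\x=\Sigma$. As $\x$ was arbitrary, $\Sigma$ is a linear space. Since $C$ lies in the square of its ideal, $C$ is of type (III), a contradiction.
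\end{proof}

\section{The case of prime moduli}

In this section and the next, $C$ is non-degenerate and not exceptional, and $p \nmid a$.

\begin{lemma}\label{prime}
For large $p$ we have $I(a/p) \ll p^{-5/2}$.
\end{lemma}

\begin{proof}
For $q=p^\nu$ let $\psi_q(x)=e(a\operatorname{Tr}_{\F_q/\F_p}(x)/p)$ and $S_\nu=\sum_{\x \in \F_q^n}\psi_q(C(\x))$. This is the alternating sum of the traces of the $\nu$-th power of Frobenius on the groups $H^i=H^i_c(\mathbb{A}^n_{\overline{\F}_p},\mathcal{L}_{\psi_p(C)})$. The sum of their dimensions is bounded in terms of $n$ \cite{Katz}, and each eigenvalue on $H^i$ has modulus $p^{w/2}$ for an integer $w \le i$, its weight \cite[\S3.3]{Del2}.

By Bertini's theorem, $C$ is non-singular on some subspace of dimension $c$ over $\overline{\F}_p$. On each translate of this subspace, $C$ is a cubic polynomial with non-singular leading form, so its compactly supported cohomology is concentrated in degree $c$ \cite[Lemme 8.5]{Del1}. By the Leray spectral sequence, $H^i=0$ for $i>2n-c$. This proves the lemma if $c \ge 5$.

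If $c=4$, we have to exclude eigenvalues of weight $2n-4$. These can only occur in $H^{2n-4}$, so they all enter $S_\nu$ with the same sign. By Dirichlet's approximation theorem, their $\nu$-th powers all have argument close to $0$ for infinitely many multiples $\nu$ of any given integer. It therefore suffices to show that
\begin{equation}\label{ext}
S_\nu \ll q^{n-5/2}
\end{equation}
for all sufficiently divisible $\nu$, where now $p$ is fixed and constants may depend on it.

Since $n>c$, we may assume that \eqref{proj} holds over $\F_q$, that the components $V$ are defined over $\F_q$, and that $q \equiv 1 \pmod 3$. Then $S_\nu=q\sum_{Q(\y)=0}\psi_q(G(\y))$. Put $d=n-3$. If there are two components, they meet in a linear space of dimension $d$. The form $G$ does not vanish identically on it, as $C$ is not of type (I), so the sum over this space is $\mathcal{O}(q^{d-1/2})$ by Weil's bound. We need the same bound for the sum over one component $V$.

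Let $X=\mathbb{P}(V)$, a normal variety of dimension $d$. By Lemma \ref{geom}(a), $G$ cuts out a geometrically prime divisor $Z$ on $X$, with multiplicity one. Summing along the lines through the origin gives
\[
\sum_{\y \in V(\F_q)}\psi_q(G(\y))=1-\#X(\F_q)+q\,\#Z(\F_q)+\sum_{\chi}\tau(\overline{\chi})\sum_{[\y] \in X(\F_q)}\chi(G(\y)),
\]
where $\chi$ runs over the two characters of order $3$ and the Gauss sums $\tau(\overline\chi)$ have modulus $q^{1/2}$. The first three terms add up to $\mathcal{O}(q^{d-1/2})$ by the Lang--Weil estimate \cite{LW}. It remains to show that the innermost sum is $\mathcal{O}(q^{d-1})$. We may restrict it to the smooth locus $U$ of $X \setminus Z$.

We work over $\overline{\F}_p$. As $Z$ is prime, all units on $U$ are constant, and $\operatorname{Pic}U=\operatorname{Cl}(X)/\Z[Z]$. The group $\operatorname{Cl}(X)$ is $\Z$ or $\Z^2$ \cite[Exercise II.6.5]{Har}, so the torsion subgroup of $\operatorname{Pic}U$ is cyclic. The Kummer sequence now gives $\dim H^1(U,\F_3) \le 1$.

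Let $\omega$ be a primitive cube root of unity, and let $\mathcal{K}$ be the rank one $\Z_3[\omega]$-sheaf on $U$ attached to the covering $t^3=G(\y)$ and to $\chi$. It is non-trivial, since $G$ has a simple zero along $Z$. Hence $H^0(U,\mathcal{K})=0$. Modulo $1-\omega$ it becomes the constant sheaf $\F_3$, and we obtain an exact sequence
\[
0 \longrightarrow \F_3 \longrightarrow H^1(U,\mathcal{K}) \xrightarrow{\ 1-\omega\ } H^1(U,\mathcal{K}) \longrightarrow H^1(U,\F_3).
\]
The finitely generated module $H^1(U,\mathcal{K})$ is thus cyclic and has non-zero torsion, so it is finite. This holds for both characters. By Poincar\'e duality, the compactly supported cohomology of $\mathcal{K} \otimes \Q$ vanishes in degrees $2d$ and $2d-1$. The character sum is therefore $\mathcal{O}(q^{d-1})$ by \cite[\S3.3]{Del2}, and \eqref{ext} follows.
\end{proof}

\section{The case of higher prime powers}

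Let $\lambda=a/p^k$ with $k \ge 1$. Our aim is the estimate
\begin{equation}\label{goal}
I(\lambda) \ll k\,p^{-1-4k/3}.
\end{equation}
For large $p$ it holds when $k=1$ by Lemma \ref{prime}, and when $k=2$ by \eqref{square}, since $c \ge 4$. We put $j_0=\lfloor (k+1)/3\rfloor$, which is the least $j$ with $k-3j \le 1$. We write $I^*(\lambda)$ for the contribution of the primitive vectors to $I(\lambda)$.

\begin{lemma}\label{rank2}
The bound \eqref{goal} holds for all large $p$ such that $C$ has no singular $\F_p$-point of rank $1$.
\end{lemma}

\begin{proof}
We first prove \eqref{goal} for $I^*(\lambda)$ and $k \ge 2$. By Lemma \ref{basic}(a), only the $\mathcal{O}(p^{n-4})$ singular classes modulo $p$ contribute. On a class of rank at least $3$, we integrate along a three-dimensional subspace on which the Hessian is non-degenerate modulo $p$, using Lemma \ref{basic}(b) with $Y=p^{k-2}$. Together these classes contribute $\ll p^{-4}p^{-3(k-2)/2}=p^{-1-3k/2}$.

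The classes of rank $2$ lie on $\mathcal{O}(p^{n-5})$ lines through the origin. For each line, Lemma \ref{lift} provides coordinates in which $C=x_0Q(y_1,y_2)+G(y_1,y_2,\z)$, with $Q$ non-degenerate modulo $p$. We have to integrate over units $x_0$ and over $y_1,y_2,\z$ divisible by $p$. The integral over $x_0$ is
\[
\mathbf{1}_{p^k \mid Q}-p^{-1}\mathbf{1}_{p^{k-1} \mid Q}.
\]
The set of $(y_1,y_2)$ with $p^j \mid Q$ has measure at most $(j+1)p^{-j}$, so the modulus of this function has integral $\ll kp^{-k}$. As $C$ is not of type (I) modulo $p$, the form $G(0,0,\z)$ takes a unit value. By \eqref{hua} in the corresponding direction, the integral over $\z$ is $\ll p^{-(n-3)}p^{-(k-3)/3}$, uniformly in $y_1,y_2$. The classes of rank $2$ thus contribute
\[
\ll p^{n-5} \cdot kp^{-k} \cdot p^{-(n-3)-(k-3)/3}=kp^{-1-4k/3}.
\]

Now we use the identity
\[
I(\lambda)=\sum_{0 \le j<j_0}p^{-jn}I^*(p^{3j}\lambda)+p^{-j_0n}I(p^{3j_0}\lambda).
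\]
As $n \ge 5$, the $j$-th term is $\ll kp^{-1-4k/3-j}$. The last term is at most $p^{-5j_0}$ if $k \le 3j_0$, and it is $\ll p^{-5j_0-5/2}$ if $k=3j_0+1$, by Lemma \ref{prime}. Both bounds suffice because $j_0 \ge 1$.
\end{proof}

\begin{lemma}\label{rank1}
The bound \eqref{goal} holds for all large $p$ such that $C$ has a singular $\F_p$-point of rank $1$.
\end{lemma}

\begin{proof}
We may assume $k \ge 3$. We start from \eqref{proj} over $\F_p$ and absorb all multiples of the quadratic form into the first term. This gives
\begin{equation}\label{normal}
C=x_0y^2+yQ(\bu,\bv)+G(\bu),
\end{equation}
with a new quadratic form $Q$. Here $G$ is non-degenerate in the $m$ variables $\bu$, and $\bv$ may be empty. By Lemma \ref{geom}(a), $G$ is absolutely irreducible. In particular $m \ge 3$, and $\Sing G$ has codimension at least $2$.

If $m=3$ and the curve $G=0$ is singular, then its singular point is unique and hence defined over $\F_p$. In this case we arrange that
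\begin{equation}\label{curve}
G=u_0Q_0(u_1,u_2)+G_0(u_1,u_2)
\end{equation}
with coprime forms $Q_0,G_0$. If moreover $Q_0$ has rank $1$, we arrange that $G=b_1u_0u_1^2+b_2u_2^3$. By Lemma \ref{lift}, we may assume that all these shapes hold over $\Z_p$, with every coefficient zero or a unit.

Let $l=\lfloor k/2\rfloor$. Integration over $x_0$ restricts $y$ to $p^{k-l}\Z_p$. Hence $I(\lambda)=p^{l-k}J$, where
\begin{equation}\label{J}
J=p^{k-l}\int_{p^{k-l}\Z_p}\int\psi\big(\lambda(yQ+G)\big)\,d\bu\,d\bv\,dy=\int_{p^l \mid Q(\bu,\bv)}\psi(\lambda G(\bu))\,d\bu\,d\bv.
\end{equation}
The two expressions remain equal if $(\bu,\bv)$ is restricted to a subset. It suffices to show that
\begin{equation}\label{Jgoal}
J \ll p^{-5k/6-1/2} \quad (k \text{ odd}), \qquad J \ll p^{-5k/6-1} \quad (k \text{ even}).
\end{equation}
For $0 \le j<j_0$ let $J_j$ be the contribution of $|\bu|=p^{-j}$, and let $J'$ be that of $|\bu| \le p^{-j_0}$. Fix $y$ and $\bv$, and for $j \le j_0$ put $\bu=p^j\w$ and $\kappa=k-3j$. Up to a constant, the phase in the first expression becomes
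\begin{equation}\label{phase}
ap^{-\kappa}\big(G(\w)+E(\w)+\ell(\w)\big), \qquad E(\w)=yp^{-j}Q(\w,\mathbf{0}),
\end{equation}
where $\ell$ is a linear form over $\Q_p$. We have $E \equiv 0 \pmod p$, because $j_0<k-l$. If $\kappa \ge 1$, we may assume that $\ell$ is integral, since otherwise each class of $\w$ modulo $p$ contributes zero by Lemma \ref{basic}(a).

\medskip
\textit{The terms $J_j$.} Here $\kappa \ge 2$, so only classes with $\nabla(G+\ell)(\w) \equiv 0 \pmod p$ contribute. The points at infinity of this variety come from $\Sing G$, so there are $\mathcal{O}(p^{m-2})$ such classes.

As $\w$ is primitive and $G$ is non-degenerate, the Hessian of $G$ at $\w$ is non-zero modulo $p$. If it has rank at least $2$, we choose vectors $\bb_1,\bb_2$ on whose span it is non-degenerate. If it has rank $1$, we choose $\bb_1$ outside its kernel and $\bb_2$ in its kernel with $G(\bb_2) \ne 0$, which is possible since $G$ is irreducible. We lift these vectors and integrate along $p(s\bb_1+t\bb_2)$. In the first case Lemma \ref{basic}(b) applies with $Y=p^{\kappa-2}$. In the second case Lemma \ref{two} applies with $|\alpha|=p^{\kappa-2}$ and $|\beta|=p^{\kappa-3}$. Either way, the mean value over the class is $\ll p^{2-5\kappa/6}$. Thus
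\begin{equation}\label{Jj}
J_j \ll p^{-jm}\cdot p^{-2}\cdot p^{2-5\kappa/6}=p^{-5k/6-j(m-5/2)}.
\end{equation}

For $j=0$ we can do better. Here $\ell \equiv 0 \pmod p$, and by the second expression in \eqref{J} only classes of $(\bu,\bv)$ with $Q \equiv 0 \pmod p$ matter. If $Q \equiv 0$ and $\nabla G \equiv 0$, then $(x_0,0,\bu,\bv)$ is a singular point of $C$ modulo $p$ for every $x_0$. So only $\mathcal{O}(p^{n-5})$ of the $p^{n-2}$ classes contribute, and
\begin{equation}\label{J0}
J_0 \ll p^{-3}\cdot p^{2-5k/6}=p^{-5k/6-1}.
\end{equation}

\medskip
\textit{The term $J'$.} If $k \le 3j_0$, then trivially $|J'| \le p^{-k}$. Suppose that $k=3j_0+1$. For $m \ge 4$, \eqref{hua} gives $J' \ll p^{-4j_0-1/3} \le p^{-k-1/3}$. For $m=3$ we have
\[
\sum_{\w \bmod p}e\left(\frac{a(G(\w)+\ell(\w))}{p}\right) \ll p^{3/2}.
\]
For non-singular $G$ this is \cite[Th\'eor\`eme 8.4]{Del1}. In the case \eqref{curve}, summation over $w_0$ leaves $p$ times a sum along a conic $Q_0=\text{const}$. The phase has a pole of order $3$ on each component of the conic, so this sum is $\mathcal{O}(p^{1/2})$ by Weil's bound for curves \cite{Bom}. Hence $J' \ll p^{-k-1/2}$ for $m=3$.

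Thus $J' \ll p^{-k}$ always, and $J' \ll p^{-13/3}$ for $k=4$. This is enough for \eqref{Jgoal} for every $k \ge 3$.

\medskip
\textit{The remaining term.} By \eqref{Jj} and \eqref{J0}, we are left with $J_1$ in the case where $m=3$ and $k=2l$ with $l \ge 3$. We show that $J_1 \ll p^{-k}$, which suffices since $k \ge 6$. Averaging the second expression in \eqref{J} over translates of $\bu$ by $p^l\Z_p^3$, we find that
\[
|J_1| \le p^{-3}\operatorname{meas}\{(\w,\bv): |\w|=1,\ p^{l-2} \mid \nabla G(\w),\ p^l \mid Q(p\w,\bv)\}.
\]
This set is empty unless $G$ has the shape \eqref{curve}. In that case $w_0$ is a unit and $p$ divides $w_1,w_2$. If $Q_0$ has rank $2$ modulo $p$, then $p^{l-2}$ divides both $w_1$ and $w_2$. Otherwise it divides $w_1$ and $w_2^2$. In both cases
\[
p^{l-2} \mid w_1, \qquad p^{\lceil l/2\rceil-1} \mid w_2.
\]
Fix such $w_1,w_2$. The form $Q(u_0,0,0,\bv)$ is not zero, as otherwise $C \in (y,u_1,u_2)^2$ would be of type (III). We bound the measure of the $(w_0,\bv)$ with $p^l \mid Q(p\w,\bv)$ in three cases.
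\begin{itemize}
\item If $Q(\mathbf{0},\bv) \ne 0$, then in a suitable direction of $\bv$ we have a quadratic polynomial whose leading coefficient is a unit. The measure is $\ll p^{-\lceil l/2\rceil}$.
\item If $Q(\mathbf{0},\bv)=0$ but some $u_0v_i$ occurs in $Q$, then $Q(p\w,\bv)$ is linear in $v_i$ with a coefficient of norm $p^{-1}$. The measure is at most $p^{1-l}$.
\item Otherwise $u_0^2$ occurs in $Q$, and the part of $Q(p\w,\bv)$ involving $w_0$ is $p^2(bw_0^2+b'w_0)$ with $b$ a unit and $p \mid b'$. As $w_0$ is a unit, the measure is at most $2p^{2-l}$.
\end{itemize}
Altogether $J_1 \ll p^{-\theta}$ with $\theta=l+\lceil l/2\rceil+\min(\lceil l/2\rceil,l-2)$, and $\theta \ge 2l$ for all $l \ge 3$.
\end{proof}

For the finitely many remaining primes, a simpler version of these arguments is enough.

\begin{lemma}\label{small}
For every fixed prime $p$ we have $I(\lambda) \ll_p kp^{-4k/3}$.
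\end{lemma}

\begin{proof}
Constants may now depend on $p$, and we may assume that $k$ is large. All changes of coordinates are in $\GL_n(\Z_p)$.

Suppose first that every non-zero singular $\Q_p$-point has rank at least $3$. Each primitive vector then lies in a ball which contributes $\mathcal{O}(|\mu|^{-3/2})$ to $I^*(\mu)$, for all $\mu \ne 0$. This follows from Lemma \ref{basic}(a) at a non-singular point and from Lemma \ref{basic}(b) with $r=3$ at a singular one. By compactness, $I^*(\mu) \ll |\mu|^{-3/2}$. As $n \ge 5$, we get $I(\lambda)=\sum_{j \ge 0}p^{-jn}I^*(p^{3j}\lambda) \ll p^{-3k/2}$.

If there is a point of rank $2$, write $C=x_0Q(y_1,y_2)+G(y_1,y_2,\z)$. Integration over $x_0$ restricts $(y_1,y_2)$ to a set of measure $\ll kp^{-k}$. Since $G(0,0,\z) \ne 0$, the integral over $\z$ is $\ll p^{-k/3}$ by \eqref{hua}.

If there is a point of rank $1$, we have \eqref{normal} with $x_0$ replaced by a linear form in which $x_0$ occurs. Again $G$ is non-degenerate and absolutely irreducible, now over $\Q_p$. Integration over $x_0$ forces $|y| \ll p^{-k/2}$, so it suffices to show that the integral over $\bu$ is $\ll p^{-5k/6}$. The region $|\bu| \le p^{-k/3}$ has measure at most $p^{-k}$. For $|\bu|=p^{-j}$ with $j<k/3$, the phase has the shape \eqref{phase} with $\|E\| \ll p^{-k/6}$.

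Given a primitive vector $\w_0$, choose $\bb_1,\bb_2$ as in the previous proof, but over $\Q_p$. If the Hessian has rank $1$, multiply $\bb_1$ by a power of $p$ so that $G(\bb_2)$ is the largest coefficient of $G(s\bb_1+t\bb_2)$. Fix a sufficiently small ball around $\w_0$, and then a sufficiently large integer $i$. The ball is invariant under translation by $p^i(s\bb_1+t\bb_2)$ for $s,t \in \Z_p$. For $\w$ in the ball and $k$ large, the phase at $\w+p^i(s\bb_1+t\bb_2)$ satisfies the hypotheses of Lemma \ref{basic}(b) with $Y \gg p^\kappa$, or those of Lemma \ref{two} with $|\alpha|,|\beta| \gg p^\kappa$. So the ball contributes $\ll p^{-5\kappa/6}$, uniformly in $\ell$. By compactness the same bound holds for the integral over all primitive $\w$. Finally, $\sum_j p^{-jm}p^{-5(k-3j)/6} \ll p^{-5k/6}$ because $m \ge 3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(a)]
Lemmas \ref{rank2}, \ref{rank1} and \ref{small} give \eqref{goal} for all $p$ and $k$. The bound for $S(q,a)$ follows from the Chinese Remainder Theorem and the divisor bound. The left side of \eqref{tail} is then
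\[
\ll \sum_{q>R}\frac{q^{-1/3+\varepsilon}}{\rad(q)} \le R^{-1/3+2\varepsilon}\prod_p\left(1+\frac{1}{p(p^\varepsilon-1)}\right) \ll R^{-1/3+2\varepsilon}. \qedhere
\]
\end{proof}

\section{The case of exceptional forms}

\begin{proof}[Proof of Theorem \ref{thm1}(b)]
Let $C$ be non-degenerate and exceptional. Let $K$ be a number field over which the finitely many objects chosen below are defined, and let $p$ run over the large primes that split completely in $K$. These objects can be reduced to $\F_p$, and $\sum 1/p=\infty$. It thus suffices to show that $A(p^k) \gg 1/p$ for some $k \le 3$.

If $c \le 3$, we choose a component of $\Sing C$ of dimension $n-c$. It has $\gg p^{n-c}$ points over $\F_p$ by \cite{LW}, so \eqref{square} gives $A(p^2) \gg p^{2-c} \ge 1/p$. This covers type (III).

If $c=n=4$, then $C$ is non-singular, and primitive vectors contribute nothing to $I(a/p^3)$. Hence $I(a/p^3)=p^{-4}$ and $A(p^3) \gg 1/p$.

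We are left with types (I) and (II) for $c \ge 4$ and $n \ge 5$. Let $N$ be the number of zeros of $C$ in $\F_p^n$. As $A(p)=p^{1-n}N-1$, it suffices to prove that
\begin{equation}\label{excess}
N \ge p^{n-1}+p^{n-2}+\mathcal{O}(p^{n-3}).
\end{equation}

Let $C=\det L(\x)$ be of type (II). There are at least $(p^2+p+1)p^{n-3}$ pairs $(\x,[\bv]) \in \F_p^n \times \mathbb{P}^2(\F_p)$ with $L(\x)\bv=0$. A point $\x$ where $L(\x)$ has rank $2$ occurs in one pair. A point where it has rank $1$ occurs in $p+1$ pairs; such points are singular, so there are $\mathcal{O}(p^{n-4})$ of them. By non-degeneracy, $L(\x)=0$ only for $\x=0$. The number of pairs is therefore $N+\mathcal{O}(p^{n-3}+p^2)$, and \eqref{excess} follows.

Let $C$ be of type (I). It is irreducible, since $c \ge 4$, so we may write $C=x_1Q_1+x_2Q_2$ in variables $x_1,x_2,\z$. For $(s:t) \in \mathbb{P}^1$ we have $C(us,ut,\z)=uF_{s,t}(u,\z)$, where
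\[
F_{s,t}(u,\z)=sQ_1(us,ut,\z)+tQ_2(us,ut,\z).
\]
Let $N_{s,t}$ be the number of zeros of this quadratic form in $\F_p^{n-1}$. Separating $u \ne 0$ from $u=0$, we obtain
\[
\sum_{(s:t) \in \mathbb{P}^1(\F_p)}N_{s,t}=N+p\,\#\{\z: Q_1(0,0,\z)=Q_2(0,0,\z)=0\}=N+\mathcal{O}(p^{n-3}),
\]
since the points $(0,0,\z)$ counted here are singular.

On a general subspace of dimension $4$, the form $C$ defines a smooth cubic surface, and the $F_{s,t}$ define the conics residual to a line on it. All but five of these are smooth. So only finitely many $F_{s,t}$ over $\Qbar$ have rank at most $2$. We choose $K$ so that the corresponding points $(s:t)$ and the linear factors of these forms are defined over $K$. Modulo $p$, each $F_{s,t}$ is then either a product of two linear forms over $\F_p$, or of rank at least $3$. In both cases $N_{s,t} \ge p^{n-2}+\mathcal{O}(p^{n-3})$. Summing over the $p+1$ points $(s:t)$ gives \eqref{excess}.
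\end{proof}

\section{The case of seven or more variables}

To deduce Theorems \ref{thm2} and \ref{thm3}, we descend from $\Qbar$ to $\Q$.

\begin{lemma}\label{descent}
Let $n \ge 7$, and let $C$ be exceptional but not of type \textup{(II)}. Then one of the following holds with rational forms $L_i$, $Q_i$ and $G$:
\begin{enumerate}
\item[(i)] $C=L_1Q_1+L_2Q_2$;
\item[(ii)] $C=L_1Q_1+G$, where $G$ is a product of three linear forms over $\Qbar$;
\item[(iii)] $C \in (L_1,L_2,L_3)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $C$ is of type (III) but not of type (I). Then $\Sing C$ contains a linear space of codimension $3$. This space is unique, because $C$ vanishes on the sum of any two such spaces. It is therefore rational, and (iii) holds.

If $C$ is of type (I), consider the pencils of linear forms over $\Qbar$ which generate an ideal containing $C$. They form a non-empty, Galois-stable set of lines in the dual projective space. If two of these lines were disjoint, then in suitable coordinates $C \in (x_1,x_2) \cap (x_3,x_4)=(x_1,x_2)(x_3,x_4)$, and $C$ would be of type (II) by \eqref{border} with $x=0$. So any two of them meet.

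If there is only one line, it is rational and (i) holds. If there are several and all pass through one point, this point is a rational linear form $L_1$. Modulo $L_1$, the form $C$ has two independent linear factors, and (ii) holds. Otherwise three of the lines form a triangle. All the lines then lie in its plane, which is consequently rational. In suitable coordinates
\[
C \in (x_1,x_2) \cap (x_1,x_3) \cap (x_2,x_3) \subset (x_1,x_2,x_3)^2,
\]
and (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
A form of type (II) or (III) is a polynomial in nine linear forms, and so it is degenerate for $n \ge 10$. If $C$ is exceptional, we are therefore in case (i) or (ii) of Lemma \ref{descent}. In case (ii), either $G$ has a rational linear factor, which brings us back to (i), or $G$ is a rational multiple of the norm of a linear form over a cubic field. Conversely, both shapes in the theorem are of type (I), and both have $h(C) \le 4$. The statements on convergence now follow from Theorem \ref{thm1}.

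When $\mathfrak{S}$ converges absolutely, it is the absolutely convergent product of the $p$-adic densities, and such a density is positive if $C$ has a non-singular zero over $\Q_p$. A non-trivial zero exists for $n \ge 10$ by \cite{Lew}. If it is singular, we obtain a non-singular one from \eqref{proj} by choosing $\y$ with $Q(\y) \ne 0$ and solving for $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{gc}, a rational subspace on which $r(\x) \le r$ has dimension at most $r$. Taking $r=0$ shows that $C$ is non-degenerate. In the three cases of Lemma \ref{descent}, consider the subspace on which the forms $L_i$ vanish. Its dimension is at least $n-2$, $n-1$ and $n-3$ respectively, while $r(\x)$ is at most $4$, $5$ and $3$ on it. For $n \ge 7$ each case contradicts \eqref{gc}. Hence $C$ is exceptional if and only if it is of type (II), and Theorem \ref{thm1} applies. For a non-degenerate form of type (II), the nine entries span the space of linear forms. So $n \le 9$, and for $n=9$ they are independent.

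Now let $D$ be a central division algebra of degree $3$ over $\Q$. Its reduced norm has no non-trivial rational zero and becomes the determinant over $\Qbar$. For $n \le 9$, let $C$ be its restriction to a lattice of rank $n$ inside an order of $D$. Then $C$ satisfies \eqref{gc} by Theorem \ref{A}, and $\sum_q|A(q)|=\infty$ by Theorem \ref{thm1}(b).

For $n=9$ and large $p$, this form is equivalent to the determinant over $\F_p$. There are $\gg p^5$ matrices of rank one over $\F_p$. At each of them the Hessian has rank $4$, as one sees at $\operatorname{diag}(1,0,0)$, where the associated quadratic form is $x_{22}x_{33}-x_{23}x_{32}$. If $H=R$ is a large integer and $R<p \le 2R$, then every class modulo $p$ contains a vector with $\|\h\|_\infty \le H$. The number of pairs in Conjecture \ref{conj} with $r=4$ is thus $\gg R^6/\log R$, whereas the conjectured bound is $R^{5+\varepsilon}$.
\end{proof}

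The lack of rational zeros in these examples is not essential, since the determinant itself satisfies \eqref{gc}. Indeed, its Hessian has rank $4$, $6$ and $9$ at matrices of rank $1$, $2$ and $3$, and there are $\mathcal{O}(P^{3j+\varepsilon})$ integer $3 \times 3$ matrices of rank $j$ with entries bounded by $P$ \cite{Katzn}.

\end{document}
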